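\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ex}[theorem]{Example}

\def\Aut{\textup{Aut}}
\def\Ind{\textup{Ind}}
\def\reg{\textup{reg}}
\def\Spec{\textup{Spec}\,}
\def\Tr{\textup{Tr}}
\def\dd{\mathfrak d}

\begin{document}
\title[On lifting generic actions on curves]{On lifting generic actions on curves: converses to the conjectures of Oort and Obus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf ABSTRACT.} Let $k$ be an algebraically closed field of characteristic $p\ge 5$. For every finite $p$-group $G$ we determine which irreducible components of the moduli stack of curves over $k$ with a faithful $G$-action lift to characteristic $0$: they are those whose generic member has only cyclic inertia groups. The new direction is a converse to the Oort Conjecture that holds action by action. Namely, each faithful action of a non-cyclic $p$-group on $k[[z]]$ is a specialization of an action that does not lift. We also prove the converse to the Obus Conjecture for all finite groups: if a group with a non-cyclic $p$-Sylow subgroup has a local action with vanishing KGB obstruction, then it has one which moreover does not lift. The proofs compare numbers of moduli in the two characteristics. The main tool is an upper bound, in terms of the different, for the ramification needed to solve a central embedding problem over $k((t))$.

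\bigskip\noindent
{\bf KEY WORDS:} curve, deformation, different, embedding problem, group, lift, moduli, obstruction, ramification, and Witt vector.

\bigskip\noindent
{\bf MSC 2020: 11S15, 12F10, 13F35, 14D15, 14G17, 14H10, 14H30, and 14H37.}

\section{Introduction}\label{S1}

For integers $a$ and $b$ we write $\llbracket a,b\rrbracket$ for the set of integers $i$ with $a\le i\le b$. We write $C_m$ for a cyclic group of order $m$. Throughout, $k$ is an algebraically closed field of characteristic $p>0$, $W(k)$ is its ring of Witt vectors, and $G$ is a finite group.

A {\it $G$-curve} is a connected smooth projective curve with a faithful action of $G$. The stabilizers of its closed points are its {\it inertia groups}. A {\it local action} of $G$ is an injective homomorphism $G\rightarrow\Aut_k(k[[z]])$. For $g\ge 2$, let $\mathcal M_g[G]$ be the moduli stack of $G$-curves of genus $g$. It is a Deligne--Mumford stack of finite type over $\mathbb Z$.

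\begin{definition}\label{D1}
A $G$-curve over $k$ (resp.\ a local action) lifts if it is the reduction of a $G$-curve over $R$ (resp.\ of an action on $R[[z]]$ by $R$-automorphisms) for some discrete valuation ring $R$ which is a finite extension of $W(k)$.
\end{definition}

A $G$-curve lifts if and only if the local actions of its inertia groups lift, and the $G$-curves that lift form a closed subset of $\mathcal M_g[G]_k$ (see Fact \ref{F2}). We say that an irreducible component of $\mathcal M_g[G]_k$ {\it lifts} if it is contained in this subset. On any other component, the $G$-curves that lift are nowhere dense.

{\bf Motivation.} The lifting problem asks for a description of the actions that lift. By the Oort Conjecture, which is a theorem of Obus--Wewers and Pop (see \cite{OW} and \cite{P}), all local actions of cyclic groups lift. In general there are two classical necessary conditions: the vanishing of the Bertin obstruction of \cite{Be} and of the finer KGB obstruction of \cite{CGH}. Both are recalled in Section \ref{S2}.

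Obus conjectured that the vanishing of the KGB obstruction suffices when the $p$-Sylow subgroup is cyclic (see \cite{O}, Conj.\ 1.9). Dang and Vasiu \cite{DV} showed that a proposed counterexample to this conjecture is not valid. Afterwards Kalita and Ray \cite{KR} lifted all local actions of the dihedral groups of order $2p^2$ for $p$ odd, and a later version of their preprint announces a refined form of the conjecture. Hayashi \cite{H} treats all dihedral groups of order $2p^n$ for $p$ odd.

All these works concern cyclic $p$-Sylow subgroups. For other groups some actions lift and some do not, and two questions arise. Can a whole component of $\mathcal M_g[G]_k$ with non-cyclic wild inertia lift? Is there any other group for which the KGB obstruction decides the lifting problem? For $p\ge 5$, we answer the first question for all $p$-groups and the second one for all finite groups.

{\bf Generic actions.} Our main result is the following one.

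\begin{theorem}\label{T1}
Suppose that $p\ge 5$. Let $X$ be a $G$-curve over $k$ of genus $g\ge 2$ each of whose inertia groups is a $p$-group or is cyclic. The three conditions below are equivalent.

\medskip
{\bf (1)} Every irreducible component of $\mathcal M_g[G]_k$ through $X$ lifts.

\smallskip
{\bf (2)} For every deformation of the $G$-curve $X$ over $k[[s]]$, the geometric generic fiber lifts.

\smallskip
{\bf (3)} All inertia groups of $X$ are cyclic.
\end{theorem}

\begin{corollary}\label{C1}
Suppose that $p\ge 5$ and that $G$ is a $p$-group.

\medskip
{\bf (1)} An irreducible component of $\mathcal M_g[G]_k$ lifts if and only if its generic member has only cyclic inertia groups.

\smallskip
{\bf (2)} If $G$ is not cyclic, then the versal deformation ring of every local action of $G$ has a minimal prime that contains $p$. In particular, this ring is never flat over $W(k)$.
\end{corollary}

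The implication $(3)\Rightarrow(1)$ of Theorem \ref{T1} comes from the Oort Conjecture. The converse is of a local nature.

\begin{definition}\label{D2}
Let $\phi$ be a local action of $G$ over $k$ and let $k'$ be an algebraic closure of $k((s))$. A local action of $G$ over $k'$ is an immediate generization of $\phi$ if it is the action at a fixed point of $G$ on the geometric generic fiber of a deformation of $\phi$ over $k[[s]]$. A generization of $\phi$ is an action obtained from $\phi$ by finitely many (possibly zero) such steps.
\end{definition}

\begin{theorem}\label{T2}
Suppose that $p\ge 5$. Every local action $\phi$ of a non-cyclic $p$-group has a generization $\phi'$ that does not lift. If the Bertin obstruction of $\phi$ vanishes, then $\phi'$ can be chosen with vanishing Bertin obstruction.
\end{theorem}

No hypothesis is made on the structure of the $p$-group or on the jumps of $\phi$. Theorem \ref{T2} fails for $p=2$, as all local actions of $C_2^2$ lift (see \cite{Pa}). We do not know whether it holds for $p=3$. Example \ref{EX1} shows that the restriction on the inertia groups in Theorem \ref{T1} cannot be dropped.

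{\bf The KGB obstruction.} A group that has a local action is of the form $P\rtimes C_m$, with $P$ a $p$-group and $p\nmid m$. The next theorem shows that the hypothesis of the Obus Conjecture cannot be weakened.

\begin{theorem}\label{T3}
Suppose that $p$ is odd and that $G=P\rtimes C_m$ with $P$ non-cyclic. If $p=3$ and $P$ is generated by two elements, suppose also that $m=1$. If $G$ has a local action over $k$ with vanishing Bertin obstruction, then it has a local action over $k$ with vanishing KGB obstruction that does not lift.
\end{theorem}

The groups that have a local action with vanishing Bertin obstruction are classified in \cite{CGH}, Thm.\ 1.8, and they include all $p$-groups. Thus, for $p$ odd, the KGB obstruction is the only obstruction for a $p$-group if and only if the group is cyclic.

{\bf On the proofs.} A local action that lifts with $N$ branch points depends on at most $N-1$ parameters (Proposition \ref{P1}). So we look for generizations that depend on more. For abelian groups the parameters are given by Artin--Schreier--Witt theory. For a general $p$-group, a change in one layer of the extension can raise the jumps of the layers above it, and then it does not define a deformation. We control this by a bound for central embedding problems (Proposition \ref{P2}). The bound isolates a cyclic normal subgroup whose jumps grow at least like powers of $p$. After all superfluous ramification is split off, this subgroup contributes about as many parameters as branch points. The layers below it then give an excess.

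{\bf On prior works.} Pagot \cite{Pa} found local actions of $C_p^2$ with vanishing KGB obstruction that do not lift, and Brewis and Wewers \cite{BrW} found such actions of generalized quaternion groups. Matignon \cite{M} constructed liftable actions of all elementary abelian $p$-groups. Dimensions of equivariant deformation spaces were studied by Bertin and M\'ezard \cite{BM} and, for a fixed ramification filtration, by Pries \cite{Pr}. Our parameters are of the kinds considered in these two papers. Proposition \ref{P4} extends Pop's deformation of cyclic covers (see \cite{P}, Key Lem.\ 3.2) to a cyclic normal subgroup that need not be central. Proposition \ref{P2} is related to the inequality of Bushnell and Henniart for Swan exponents of minimal representations (see \cite{BH}, Thm.\ AS). The use of large jumps in prescribed congruence classes in Section \ref{S8} follows \cite{CGH}. The results of \cite{DV}, \cite{KR}, and \cite{H} are not used.

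Section \ref{S2} fixes the notation. Sections \ref{S3} to \ref{S5} treat fields of definition, embedding problems, and deformations. Theorems \ref{T2}, \ref{T1}, and \ref{T3} are proved in Sections \ref{S6}, \ref{S7}, and \ref{S8}. Section \ref{S9} contains two examples.

\section{Preliminaries on ramification}\label{S2}

Let $K:=k((t))$ and let $\Pi$ be its absolute Galois group. Let $(\Pi^x)_{x\ge -1}$ be the ramification filtration in the upper numbering, so that $\Pi^x=\Pi$ for $x\le 0$. For a finite separable extension $L$ of $K$ we write $\Pi_L$ for its absolute Galois group. All homomorphisms out of $\Pi$ are continuous with finite image. A local action of $G$, together with a uniformizer $t$ of its ring of invariants, amounts to a conjugacy class of surjections $\phi:\Pi\rightarrow G$, and we use the same letter for both. When $k$ is enlarged we keep the notation $\Pi$. Such an extension does not change ramification filtrations.

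{\bf Invariants.} For a homomorphism $\phi$ out of $\Pi$, let $u(\phi)$ be the largest $x\ge 0$ with $\phi(\Pi^x)\neq 1$, and let $u(\phi):=0$ if $\phi$ is trivial. We put
$$\delta(\phi):=\int_0^{\infty}\Bigl(1-\frac{1}{|\phi(\Pi^x)|}\Bigr)dx,\qquad \dd(\phi):=\delta(\phi)+1-\frac{1}{|\phi(\Pi)|},$$
and $\omega(\phi):=\frac{p}{p-1}\delta(\phi)$. Let $L$ be the field cut out by $\phi$ and let $e:=[L:K]$. By \cite{S1}, Ch.\ IV, the exponent of the different of $L/K$ is $e\,\dd(\phi)$, and
\begin{equation}\label{EQ1}
\Pi^x=\Pi_L^{e(x-\delta(\phi))}\quad\textup{for}\quad x>u(\phi).
\end{equation}
If $\phi(\Pi)$ is a $p$-group, then $\delta(\phi)\le u(\phi)\le\omega(\phi)$.

{\bf Characters.} A {\it standard polynomial} is a polynomial in $t^{-1}$ all of whose exponents are prime to $p$. Those of degree at most $x$ form a vector space of dimension
$$\nu(x):=\lfloor x\rfloor-\lfloor x/p\rfloor\ge (1-1/p)(x-1).$$
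For a Witt vector $Y=(Y_0,Y_1,\ldots)$ over an algebraic closure of $K$, let $\|Y\|$ be the maximum of $0$ and of the numbers $-v_K(Y_i)/p^i$. Then $\|Y+Y'\|\le\max(\|Y\|,\|Y'\|)$, $\|YY'\|\le\|Y\|+\|Y'\|$, $\|FY\|=p\|Y\|$, and $\|VY\|\le\|Y\|/p$. Let $\wp:=F-1$. Let $D$ be the group $\mathbb Q_p/\mathbb Z_p$, written multiplicatively.

Each character $\Pi\rightarrow\mathbb Z/p^{r+1}\mathbb Z$ is defined by a unique Witt vector $Y$ whose entries are standard polynomials, and its last jump is $p^r\|Y\|$ (e.g., see \cite{O}, Sect.\ 2). Bringing a vector to this form does not increase $\|\cdot\|$. Hence we have the following fact.

\begin{fact}\label{F1}
{\bf (1)} If $Y\in W_{r+1}(K)$ and $\|Y\|\le w$, then its character $\chi$ satisfies $u(\chi)\le p^rw$. The inequality is strict if $w$ is a positive multiple of $p$.

\smallskip
{\bf (2)} For $\chi:\Pi\rightarrow D$, the number $u(\chi)$ is an integer and $u(\chi)\ge p\,u(\chi^p)$. There is a character $\alpha$ with $\alpha^p=1$ and $u(\chi\alpha)=p\,u(\chi^p)$.
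\end{fact}

{\bf Obstructions.} Let $\phi$ be a local action of $G$ with Artin character $a_{\phi}$. For a non-trivial cyclic subgroup $U=\langle\sigma\rangle$ let $\iota(U):=-a_{\phi}(\sigma)$, which is the order of $\sigma(z)-z$. Let $T$ run through the conjugacy classes of non-trivial cyclic subgroups of $G$. By \cite{CGH}, Prop.\ 2.1 and Thm.\ 2.3, there are unique rational numbers $n_T$ with
$$a_{\phi}=\sum_T n_T(\reg_G-\Ind_T^G1),$$
and they are given in terms of the M\"obius function $\mu$ by
\begin{equation}\label{EQ2}
[N_G(T):T]\,n_T=\sum_{U\supset T,\; U\textup{ cyclic}}\mu([U:T])\,\iota(U).
\end{equation}
The {\it Bertin obstruction} vanishes if all $n_T$ are non-negative integers. In this case $\sigma\neq 1$ has $\iota(\langle\sigma\rangle)$ fixed points on the $G$-set $\mathcal S_{\phi}:=\sqcup_T\, n_T(G/T)$. If $\phi$ lifts, then $n_T$ is the number of geometric branch points of type $T$ on the generic fiber of any lift. Let $N(\phi):=\sum_T n_T$.

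The {\it HKG curve} of $\phi$ is the $G$-cover $X$ of the $t$-line $\mathbb P^1_k$ which gives $\phi$ at $0$, is tame at $\infty$, and is \'etale elsewhere (see \cite{K}, Thm.\ 1.4.1). The {\it KGB obstruction} vanishes if there is a $G$-curve $\mathfrak X$ in characteristic $0$ such that $\mathfrak X/\Delta$ and $X/\Delta$ have equal genera for all subgroups $\Delta$. This implies the vanishing of the Bertin obstruction (see \cite{CGH}, Sect.\ 4).

For a normal subgroup $H$, the Artin character of $\phi\bmod H$ is obtained by averaging $a_{\phi}$ over $H$. So the vanishing of the Bertin obstruction passes to quotients, and for every $\phi$ we have
\begin{equation}\label{EQ3}
\dd(\phi\bmod H)=\sum_T n_T\Bigl(1-\frac{1}{|TH/H|}\Bigr).
\end{equation}

\begin{lemma}\label{L1}
Let $G=P\rtimes C_m$ with $m>1$. If the Bertin obstruction of $\phi$ vanishes, then exactly one orbit of $\mathcal S_{\phi}$ has stabilizers not contained in $P$, and this orbit contains a point fixed by $C_m$.
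\end{lemma}

\begin{proof}
Each non-trivial element of $C_m$ has exactly one fixed point, which must be the fixed point of a generator. A stabilizer not contained in $P$ contains a conjugate of such an element.
\end{proof}

{\bf Ramification series.} Let $\phi:\Pi\rightarrow G$ be surjective with $|G|=p^n$. We refine the chain of the groups $\phi(\Pi^x)$ to a chain of normal subgroups
$$G=H_0\supset H_1\supset\cdots\supset H_n=1,\qquad [G:H_l]=p^l.$$
Let $\phi_l:=\phi\bmod H_l$, and let $u_l$, $\delta_l$, $\omega_l$, and $\dd_l$ be its invariants. Thus $u_1\le\cdots\le u_n$ are the upper jumps counted with multiplicity. They need not be integers. The definitions give
\begin{equation}\label{EQ4}
\omega_l=u_l+\frac{\omega_{l-1}}{p},\qquad \dd_l=\Bigl(1-\frac1p\Bigr)(u_l+1)+\frac{\dd_{l-1}}{p}.
\end{equation}
Let $T_l$ be the image of $T$ in $G/H_l$. Let $\epsilon_l(T):=1$ if $T_l\supset H_{l-1}/H_l$, and let $\epsilon_l(T):=1-1/|T_l|$ otherwise. Equations (\ref{EQ3}) and (\ref{EQ4}) give
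\begin{equation}\label{EQ5}
u_l+1=\sum_T n_T\,\epsilon_l(T).
\end{equation}

\begin{lemma}\label{L2}
Suppose that $G$ is a $p$-group and that the Bertin obstruction of $\phi$ vanishes.

\medskip
{\bf (1)} If $i<n$ and $H_i$ is cyclic, then $N(\phi)\le u_n+1+\dd_i/(p-1)$.

\smallskip
{\bf (2)} If $G\cong C_p^2$, then $N(\phi)=u_2+1+(u_1+1)/p$.

\smallskip
{\bf (3)} If $G$ is not cyclic, then $p\mid u_1+1$. Hence $u_l\ge p-1$ and $\dd_l\ge p-1$ for all $l\ge 1$.
\end{lemma}

\begin{proof}
By Equation (\ref{EQ5}), $N(\phi)-u_n-1=\sum n_T/|T|$, where the sum is over the $T$ that do not contain $H_{n-1}$. If $H_i$ is cyclic, such a $T$ meets $H_i$ trivially, and so $1/|T|\le(1-1/|T_i|)/(p-1)$. Thus part (1) follows from Equation (\ref{EQ3}). For $G\cong C_p^2$ and $i=1$ all the estimates are equalities, which gives part (2). For part (3), we apply part (2) to a quotient $C_p^2$ of $G$ that surjects onto $G/H_1$. Its jumps are integers and the first one is $u_1$.
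\end{proof}

\section{On fields of definition of liftable actions}\label{S3}

\begin{fact}\label{F2}
{\bf (1)} The morphism from the deformation functor of a $G$-curve to the product of the deformation functors of its local actions, one for each ramified orbit, is formally smooth.

\smallskip
{\bf (2)} Let $\mathcal M$ be a Deligne--Mumford stack of finite type over $\mathbb Z$. A point of $\mathcal M(k)$ lifts to a finite extension of $W(k)$ if and only if it lies in the closure of $\mathcal M_{\mathbb Q}$.
\end{fact}

Part (1) is \cite{BM}, Thm.\ 3.3.4. Part (2) holds because the schematic closure commutes with the flat base change to $W(k)$, and because a flat $W(k)$-scheme of finite type has a quasi-section through each closed point of its special fiber.

Let $k_1\subset k$ be an algebraically closed subfield. We say that $\phi$ is {\it defined over $k_1$ with respect to $t$} if it factors through the absolute Galois group of $k_1((t))$. A character of order $p$ is defined over $k_1$ if and only if its standard polynomial has coefficients in $k_1$.

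\begin{proposition}\label{P1}
Let $\phi$ be a wildly ramified local action that lifts, and let $t$ be any uniformizer of its ring of invariants. Then $\phi$ is defined with respect to $t$ over a field of transcendence degree at most $N(\phi)-1$ over $\mathbb F_p$.
\end{proposition}

\begin{proof}
Let $X$ be the HKG curve of $\phi$. It has $1+\varepsilon$ branch points, where $\varepsilon=0$ if $G$ is a $p$-group and $\varepsilon=1$ otherwise. Let $\mathcal H$ be the stack of $G$-curves of the same genus as $X$ together with a finite $G$-invariant morphism of degree $|G|$ to $\mathbb P^1$. It is a Deligne--Mumford stack of finite type over $\mathbb Z$ on which $\textup{PGL}_2$ acts.

By Fact \ref{F2}(1), the point $x\in\mathcal H(k)$ given by $X$ lifts, and the generic fiber of the lift has $N(\phi)+\varepsilon$ branch points. In characteristic $0$ the number of branch points is locally constant, and there are only finitely many $G$-covers with a given branch locus. So $x$ lies in the closure of a component of $\mathcal H_{\mathbb Q}$ of dimension at most $N(\phi)+\varepsilon$.

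The fiber of this closure over $\mathbb F_p$ has the same dimension and is stable under $\textup{PGL}_2$. Its locus of covers with $1+\varepsilon$ branch points maps equivariantly to the homogeneous space of sets of $1+\varepsilon$ points of $\mathbb P^1$. So the fiber of this map through $x$ has dimension at most $N(\phi)-1$. As this fiber is defined over $\mathbb F_p$, the proposition follows.
\end{proof}

The freedom in the choice of $t$ already gives about $\dd(\phi)$ parameters.

\begin{lemma}\label{L3}
Let $k\subset k_1\subset k'$ be algebraically closed fields. Let $\phi$ be a local action over $k$. Let $t_*$ be a uniformizer of $k'((t))$ such that
$$t=\sum_{1\le a<\dd(\phi)}c_a\,t_*^a\quad\textup{with}\quad c_a\in k'.$$
If the extension of $\phi$ to $k'$ is defined over $k_1$ with respect to $t_*$, then all $c_a$ belong to $k_1$.
\end{lemma}

\begin{proof}
Assume the contrary. Let $E$ be the separable closure in $k'$ of the field generated by $k_1$ and the $c_a$. There is a $k_1$-derivation $\partial$ of $E$ that does not kill all $c_a$.

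Let $k((z))/k((t))$ and $k_1((z_*))/k_1((t_*))$ be the two models of $\phi$. The field $E((t))=E((t_*))$ is separably closed in $k'((t))$. Indeed, a series that is algebraic over $E((t))$ has finitely many conjugates under $\Aut(k'/E)$, so its coefficients are purely inseparable over $E$. Thus it lies in the completion of a purely inseparable extension of $E((t))$, and a henselian valued field of rank one is separably closed in its completion. It follows that the two models become isomorphic over $E((t))$. So we can identify $E[[z]]=E[[z_*]]$.

Applying $\partial$ to the coefficients with respect to $z$ and to $z_*$, we get two derivations $\partial_1$ and $\partial_2$ of this ring with $\partial_1(t)=\partial_2(t_*)=0$. Their difference is continuous and $E$-linear, so it is a multiple of $d/dz$. Hence
$$(\partial_2-\partial_1)(t)=\sum_a\partial(c_a)\,t_*^a$$
is divisible by $dt/dz$. Its order in $t_*$ is therefore at least $\dd(\phi)$. But it is a non-zero polynomial of degree less than $\dd(\phi)$, a contradiction.
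\end{proof}

\section{On central embedding problems}\label{S4}

As $\Pi$ has $p$-cohomological dimension $1$, each embedding problem for $\Pi$ whose kernel is $D$ or a finite $p$-group has a solution. We bound the ramification of the best solution.

\begin{proposition}\label{P2}
Let $1\rightarrow D\rightarrow\widetilde G\rightarrow G\rightarrow 1$ be a central extension of a finite $p$-group. Every $\phi:\Pi\rightarrow G$ has a lift $\rho:\Pi\rightarrow\widetilde G$ with $u(\rho)\le\omega(\phi)$.
\end{proposition}

\begin{proof}
We use the class field theory of \cite{S2}. It identifies $\Pi^{\textup{ab}}$ with the fundamental group of the proalgebraic group $U_K$ of units. For an integer $i\ge 1$, it identifies the $i$-th graded piece of the ramification filtration of $\Pi^{\textup{ab}}$ with $\pi_1(U_K^i/U_K^{i+1})$. It is compatible with automorphisms, and inclusions of Galois groups correspond to norms.

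We argue by induction on $|\phi(\Pi)|$, the case of a trivial $\phi$ being clear. Let $\rho$ be a lift with $w:=u(\rho)>\omega(\phi)$. It suffices to show that $w$ is an integer and that there is a lift with a smaller last jump.

Let $K_1/K$ be a cyclic extension of degree $p$ inside the field cut out by $\phi$. Let $v$ be its jump, $\sigma$ a generator of its group, and $\Pi_1:=\Pi_{K_1}$. Let $\omega'$ be the invariant $\omega$ of $\phi|\Pi_1$, computed over $K_1$. Applying Equation (\ref{EQ1}) to the tower, we get $\omega(\phi)=v+\omega'/p$. Moreover, $\Pi^w=\Pi_1^b$ with
$$b:=v+p(w-v)>v+\omega'.$$
By induction, $\rho|\Pi_1=\rho_1\chi$, where $\rho_1$ is a lift of $\phi|\Pi_1$ with $u(\rho_1)\le\omega'$ and $\chi:\Pi_1\rightarrow D$ is a character. Then $u(\chi)=b$. So $i:=b-v$ is a positive integer.

On the normal subgroup $\Pi_1^i$ of $\Pi$ we have $\chi=\rho$, as $i>\omega'$. The values of $\chi$ are central and $\rho$ is defined on all of $\Pi$. Hence $\chi^{\sigma}=\chi$ on $\Pi_1^i$.

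Assume that $p\nmid i$. If $y$ is a uniformizer of $K_1$ and $\sigma(y)=y(1+cy^v+\cdots)$, then
$$\frac{\sigma(1+ay^i)}{1+ay^i}\equiv 1+iac\,y^{b}\pmod{y^{b+1}}.$$
So $\sigma-1$ induces an isomorphism $U_{K_1}^i/U_{K_1}^{i+1}\rightarrow U_{K_1}^b/U_{K_1}^{b+1}$. Thus $\chi$ is trivial on $\Pi_1^b$, a contradiction. Therefore $p\mid i$, and $w=v+i/p$ is an integer.

As $w>v$, the norm induces an isomorphism $U_{K_1}^b/U_{K_1}^{b+1}\rightarrow U_K^w/U_K^{w+1}$ (see \cite{S1}, Ch.\ V, Sect.\ 3, Prop.\ 5). Since $D$ is divisible, there is a character $\chi':\Pi\rightarrow D$ with $u(\chi')=w$ that agrees with $\chi$ on $\Pi^w=\Pi_1^b$. The lift $\rho\chi'^{-1}$ is trivial on $\Pi^w$, as required.
\end{proof}

For a kernel of order $p$ we get the following consequence.

\begin{proposition}\label{P3}
Let $G$ be a finite $p$-group with normal subgroups $Z\subset A$ of orders $p$ and $p^2$. Let $\phi:\Pi\rightarrow G$ be a homomorphism, not necessarily surjective. Put $u:=u(\phi\bmod Z)$ and $\omega:=\omega(\phi\bmod A)$.

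\medskip
{\bf (1)} If $u(\phi)>u+\omega/p$, then $u(\phi)$ is an integer.

\smallskip
{\bf (2)} If $A$ is cyclic and $u>\omega$, then $u(\phi)\ge pu$, and $\phi\bmod Z$ has a lift to $G$ with last jump at most $pu$.

\smallskip
{\bf (3)} If $A$ is not cyclic or $u\le\omega$, then $\phi\bmod Z$ has a lift to $G$ whose last jump is either at most $u+\omega/p$, or a multiple of $p$ that is at most $u+(p-1)\omega$.
\end{proposition}

\begin{proof}
We identify $Z$ with a subgroup of $D$ and form the central product $\widetilde G$ of $G$ and $D$ along $Z$. The definition of $\delta$ gives $\omega(\phi\bmod Z)\le u+\omega/p$. So by Proposition \ref{P2} we can write
$$\phi=\rho\chi,\qquad \rho:\Pi\rightarrow\widetilde G,\qquad \chi:\Pi\rightarrow D,\qquad u(\rho)\le u+\omega/p.$$
Part (1) follows, as in its situation $u(\phi)=u(\chi)$.

Let $v:=u(\phi\bmod A)$, so that $v\le\min(u,\omega)$. We check the following property.

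\medskip
{\bf ($\sharp$)} If $x>v$ and $\rho(\Pi^x)$ has an element of order greater than $p$, then $px\le u+(p-1)\omega$.

\medskip
Let $L$ be the field cut out by $\phi\bmod A$ and let $\delta:=(1-1/p)\omega$. On $\Pi_L$ the homomorphism $\rho$ takes values in the abelian group $AD$. Fact \ref{F1}(2) over $L$ and Equation (\ref{EQ1}) give $u(\rho)-\delta\ge p(x-\delta)$. Thus
$$px\le u+\frac{1+(p-1)^2}{p}\,\omega\le u+(p-1)\omega,$$
and ($\sharp$) holds.

Let $x:=u(\chi^p)$. By Fact \ref{F1}(2) there is $\alpha:\Pi\rightarrow Z$ with $u(\chi\alpha)=px$. The last jump of $\phi\alpha$ is either at most $u+\omega/p$ or equal to $px$. If $x\le v$, then $px\le u+(p-1)\omega$. If $x>v$ and $\phi(\Pi^x)$ is killed by $p$, then $\rho^p=\chi^{-p}\neq 1$ on $\Pi^x$, and the same bound follows from ($\sharp$). In the remaining case $A$ is cyclic and $\phi(\Pi^x)=A$, so $px\le pu$. This proves part (3) and the second assertion of part (2).

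Finally, suppose that $A$ is cyclic and $u>\omega$. Then $\phi(\Pi^u)=A$. If we had $x<u$, then $\rho^p=\phi^p\neq 1$ on $\Pi^u$, and ($\sharp$) would give $u\le\omega$. So $u(\chi)\ge px\ge pu>u(\rho)$, and hence $u(\phi)\ge pu$.
\end{proof}

\section{On deformations by twisting}\label{S5}

In this section $p\ge 5$ and $\phi:\Pi\rightarrow G$ is a surjection onto a group of order $p^n$, with the notation of Section \ref{S2}. Let $k'$ be an algebraic closure of $k((s))$ and let
$$S:=k[[s,t]]\Bigl[\frac{1}{t(t-s)}\Bigr].$$
It is a $K$-algebra with $S/sS=K$. A $G$-torsor $\Phi$ over $S$ gives homomorphisms $\Phi^0$ and $\Phi^s$ from the absolute Galois groups of $k'((t))$ and $k'((t-s))$ to $G$.

A homomorphism $\psi:\Pi\rightarrow G$ is {\it bounded by} a sequence $-1\le w_1\le\cdots\le w_n$ if $\psi(\Pi^x)\subset H_l$ for all $l$ and all $x>w_l$. In this case
\begin{equation}\label{EQ6}
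p^n\,\dd(\psi)\le\sum_{l=1}^n(w_l+1)(p^l-p^{l-1}).
\end{equation}
If $w_1>0$, then equality holds if and only if $\psi$ is surjective with ramification series $(H_l)$ and jumps $(w_l)$.

The next lemma is a form of the well-known criterion of Kato on differents (cf.\ \cite{GM}, Ch.\ I, Subsect.\ 3.4).

\begin{lemma}\label{L4}
Suppose that $\Phi$ reduces to $\phi$ modulo $s$, that $\Phi^0$ is bounded by $(w_l)$ with $w_1>0$, and that $\Phi^s$ is bounded by $(u_l-w_l-1)$. Then $\Phi^0$ is an immediate generization of $\phi$ with ramification series $(H_l)$ and jumps $(w_l)$.
\end{lemma}

\begin{proof}
We replace $k[[s]]$ by a finite extension $\mathcal O$ over which the normalizations at $t=0$ and $t=s$ over $k'$ are defined. The ring $\mathcal O$ is again a power series ring over $k$. The normalization $B$ of $\mathcal O[[t]]$ in $\Phi$ is a free module. Its discriminant is a unit times $t^a(t-s)^b$, with $a=p^n\dd(\Phi^0)$ and $b=p^n\dd(\Phi^s)$.

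So $B\otimes_{\mathcal O}k$ is an order of discriminant $t^{a+b}$ in the field cut out by $\phi$. Hence $a+b\ge p^n\dd(\phi)$, with equality only if the order is maximal. Inequality (\ref{EQ6}) gives $a+b\le p^n\dd(\phi)$. Thus $B\cong\mathcal O[[z]]$, and (\ref{EQ6}) is an equality for $\Phi^0$.
\end{proof}

Let $A$ be an abelian normal subgroup of $G$, on which $\Pi$ acts through $\phi$. For a $K$-algebra $S'$, a class $c\in H^1(S',A)$ defines a twisted $G$-torsor $c\cdot\phi$ over $S'$: one multiplies $\phi$ by a cocycle. We construct classes with controlled ramification.

\begin{lemma}\label{L5}
Let $A$ be $\mathbb Z/p^h\mathbb Z$ or $\mathbb F_p^2$, with an action $\theta$ of $\Pi$ through a $p$-group. Let $v:=u(\theta)$ and let $A_1\subset A$ be a submodule of index $p$. There are classes $c_f\in H^1(S',A)$, functorial in pairs formed by a $K$-algebra $S'$ and an element $f\in S'$, such that $c_0=0$, the class $c_f\bmod A_1$ is the Artin--Schreier class of $f$, and the estimates below are true.

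\medskip
{\bf (1)} Let $A$ be cyclic. If $f\in k'((t))$ has a pole of order at most $w$ and $3w\ge v$, then $c_f\bmod p^{r+1}$ vanishes on $\Pi^x$ for $x>p^rw$.

\smallskip
{\bf (2)} Let $A$ be cyclic. If $f\in k'((t-s))$ has a pole of order at most a positive multiple $w$ of $p$, then $c_f\bmod p^{r+1}$ is a character with last jump less than $p^rw$.

\smallskip
{\bf (3)} Let $A=\mathbb F_p^2$. If $f\in k'((t))$ has a pole of order at most $w$, then $c_f$ vanishes on $\Pi^x$ for $x>w+v$.
\end{lemma}

\begin{proof}
Let $L$ be the field cut out by $\theta$. A $\Pi$-invariant element of $A\otimes W(S'\otimes_KL)$ defines a class in $H^1(S',A)$, namely its fiber under $\wp$. Over $L$ this is the usual Artin--Schreier--Witt class.

Let $A$ be cyclic. We write $\theta=\exp(p\lambda)$ with $\lambda:\Pi\rightarrow\mathbb Z/p^{h-1}\mathbb Z$. Let $y\in W_{h-1}(L)$ be such that $\gamma(y)=y+\lambda(\gamma)$ for $\gamma\in\Pi$ and $\wp(y)$ is in standard form. Then $\|y\|\le v/p$. The element
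$$\eta:=\exp(-py)=\sum_{a\ge 0}\frac{(-p)^a}{a!}\,y^a\in W_h(L)$$
satisfies $\gamma(\eta)=\theta(\gamma)^{-1}\eta$. Let $c_f$ be the class of $[f]\eta$.

Part (2) follows from Fact \ref{F1}(1), as $L$ embeds into $k'[[t-s]]$.

Part (1) is clear for $r=0$, so let $r\ge 1$. Put $b(a):=a-v_p(a!)$. For $a\ge 1$ we have $b(a)-1\ge(a-1)/2$, and hence $a\le p^{b(a)-1}$. Modulo the image of $\wp$, multiplication by $p$ agrees with $V$. So over $L$ the vector $[f]\eta$ is equivalent to $[f]+Y$, where $Y$ is a sum of $\mathbb Z_p$-multiples of the vectors $V^{b(a)}([f]y^a)$ with $a\ge 1$. Thus
$$\|Y\|\le\max_{a\ge 1}\frac{w+av/p}{p^{b(a)}}\le\frac{w+v/p}{p}.$$
By Fact \ref{F1}(1) over $L$, Equation (\ref{EQ1}), and the inequality $\delta(\theta)\le v$, the character of $Y$ modulo $p^{r+1}$ vanishes on $\Pi^x$ for $x>p^{r-1}(w+v/p)+v$. This bound is at most $p^{r-1}(w+\frac65v)\le p^rw$. The character of $[f]$ modulo $p^{r+1}$ vanishes on $\Pi^x$ for $x>p^rw$ as well. So part (1) holds.

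Let $A=\mathbb F_p^2$. In a suitable basis $\gamma(a,b)=(a,b+\lambda(\gamma)a)$ and $A_1=0\oplus\mathbb F_p$. Let $y\in L$ be attached to $\lambda$ as above, and let $c_f$ be the class of $(f,-fy)$. As $\|fy\|\le w+v/p$ and $\delta(\theta)=v-v/p$, part (3) follows from Equation (\ref{EQ1}).
\end{proof}

If $H_{l-1}$ is cyclic, we write $c_{l,f}$ for the class $c_f$ attached to $A=H_{l-1}$. The construction is defined over any field of definition of $\phi$ and $f$. Next we split superfluous ramification off to a second branch point.

\begin{proposition}\label{P4}
Let $l\in\llbracket2,n\rrbracket$ be such that $H_{l-1}$ is cyclic and $u_l,\ldots,u_n$ are integers with $u_{i+1}\ge pu_i$ for $i\in\llbracket l,n-1\rrbracket$. Suppose that $u_l-p\ge\omega_{l-1}$ and that $\phi_{l-1}$ has a lift to $G/H_l$ with last jump at most $u_l-p$.

\medskip
{\bf (1)} There is an immediate generization $\phi'$ of $\phi$ with jumps $u_i':=u_i$ for $i<l$ and $u_i':=u_i-p^{i-l+1}$ for $i\ge l$.

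\smallskip
{\bf (2)} If the Bertin obstruction of $\phi$ vanishes, then so does that of $\phi'$.
\end{proposition}

\begin{proof}
Let $\omega_i'$ and $\dd_i'$ be obtained from the $u_i'$ by Equation (\ref{EQ4}). For $i\ge l$ we have $u'_{i+1}\ge pu'_i$, and so by induction $u'_i\ge\omega'_{i-1}$. The group $G$ acts on $H_{l-1}$ through $G/H_{l-1}$. So Lemma \ref{L5}(1) applies to the classes $c_{i,f}$ with $i\ge l$ whenever $w\ge u_l'$.

We choose inductively elements $f_i\in K$, for $i\in\llbracket l,n\rrbracket$, with poles of order at most $u_i$, such that
$$\psi^{(i)}:=(-c_{l,f_l}-\cdots-c_{i,f_i})\cdot\phi$$
satisfies $u(\psi^{(i)}\bmod H_a)\le u'_a$ for all $a\le i$. We start with $\psi^{(l-1)}:=\phi$. By Lemma \ref{L5}(1), $u(\psi^{(i-1)}\bmod H_i)\le u_i$. Also, $\psi^{(i-1)}\bmod H_{i-1}$ has a lift to $G/H_i$ with last jump at most $u'_i$. For $i=l$ this is a hypothesis. For $i>l$, Proposition \ref{P3}(2) and (3) give a lift with last jump at most
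$$\max\bigl(pu'_{i-1},\,u'_{i-1}+(p-1)\omega'_{i-2}\bigr)=pu'_{i-1}\le u'_i.$$
The two lifts differ by an Artin--Schreier character with jump at most $u_i$. We take $f_i$ to be its standard polynomial.

Now let $f_{i,s}:=f_i\cdot\bigl(t/(t-s)\bigr)^{p^{i-l+1}}\in S$ and
$$\Phi:=\Bigl(\sum_{i=l}^nc_{i,f_{i,s}}\Bigr)\cdot\psi^{(n)}.$$
It reduces to $\phi$ modulo $s$. The function $f_{i,s}$ has poles of order at most $u'_i$ at $t=0$ and at most $p^{i-l+1}$ at $t=s$. By Lemma \ref{L5}(1) and (2), $\Phi^0$ is bounded by $(u'_i)$ and $\Phi^s$ is bounded by $(-1,\ldots,-1,p-1,p^2-1,\ldots)$. So part (1) holds for $\phi':=\Phi^0$ by Lemma \ref{L4}.

For part (2), counting the zeros of $\sigma(z)-z$ on the two fibers shows that $a_{\phi}-a_{\phi'}$ is induced from the Artin character of $\Phi^s$. The image of $\Phi^s$ lies in the cyclic group $H_{l-1}$, and its numbers $n_T$ are integers by the Hasse--Arf Theorem. So the numbers $n'_T$ of $\phi'$ are integers, and $n'_T=n_T\ge 0$ unless $T=H_{i-1}$ with $i\ge l$.

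For these $T$ we use induction on $i$. By Equations (\ref{EQ5}) and (\ref{EQ3}),
$$n'_{H_{i-1}}\ge u'_i+1-\sum_{T\not\subset H_{i-1}}n'_T\ge u'_i+1-\frac{p}{p-1}\,\dd'_{i-1}>u'_i-\omega'_{i-1}-1\ge -1.$$
Thus the integer $n'_{H_{i-1}}$ is non-negative.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S6}

If the Bertin obstruction of $\phi$ does not vanish, then $\phi$ itself does not lift. So we assume that it vanishes. We replace $\phi$ by a generization for which $\dd$ is minimal among those with vanishing Bertin obstruction, and we call its base field $k$ again. Let $N:=N(\phi)$.

{\bf Step 1: the cyclic part.} We call $l\in\llbracket1,n-1\rrbracket$ {\it regular} if $H_{l-1}/H_{l+1}$ is cyclic and $u_l>\omega_{l-1}$. Let $j\in\llbracket1,n\rrbracket$ be minimal such that all $l\in\llbracket j,n-1\rrbracket$ are regular. For such an $l$, the $p$-th power of an element of $H_{l-1}\setminus H_l$ lies in $H_l\setminus H_{l+1}$. Hence $H_{j-1}$ is cyclic. As $G$ is not cyclic, $j\ge 2$ and $j-1$ is not regular. We put
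$$u:=u_{j-1}.$$

By Proposition \ref{P3}(2) and Equation (\ref{EQ4}), we have $u_{l+1}\ge pu_l>\omega_l$ for $l\in\llbracket j,n-1\rrbracket$. If $u_j\le\omega_{j-1}$, then $j=n$.

For the rest of this step suppose that $u_j>\omega_{j-1}$. Then $u_j,\ldots,u_n$ are integers by Proposition \ref{P3}(1). By the minimality of $\dd$, the hypotheses of Proposition \ref{P4} fail for every $l\ge j$. In view of Proposition \ref{P3}(2), this gives $u_{l+1}<pu_l+p$ for $l\ge j$. So $\lfloor u_{l+1}/p\rfloor=u_l$, and
\begin{equation}\label{EQ7}
\sum_{l=j}^n\nu(u_l)=u_n-\lfloor u_j/p\rfloor.
\end{equation}
In view of Proposition \ref{P3}(3), it also gives
\begin{equation}\label{EQ8}
u_j<p+\max\bigl(\omega_{j-1},\,p\lfloor M/p\rfloor\bigr),\quad\textup{where}\quad M:=u+p\,\delta_{j-2}.
\end{equation}

{\bf Step 2: twisting the layer below the cyclic part.} We define a pair $(i,w)$ and a generization $\phi'$ of $\phi$ with the same ramification filtration. If $u_j\le(p-2)\delta_{j-1}$, let $(i,w):=(j-1,0)$ and $\phi':=\phi$.

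Suppose that $u_j>(p-2)\delta_{j-1}$. As $\delta_{j-1}\ge(1-1/p)u$, we have $u_j\ge 2u$ and $u_j\ge pu/3$. Let $i:=j-2$. We choose an abelian normal subgroup $A$ and a number $w$ as follows.

If $H_{j-2}$ is cyclic, let $A:=H_{j-2}$ and $w:=\min(u,u_j/p)$. The action of $\Pi$ on $A$ has last jump at most $u\le 3w$, and $p^rw\le u_{j-1+r}$ for all $r\ge 0$.

If $H_{j-2}$ is not cyclic, let $w:=u$. As $p$ is odd and $H_{j-2}$ has the cyclic subgroup $H_{j-1}$ of index $p$, the elements of $H_{j-2}$ killed by $p$ form a subgroup $A\cong C_p^2$ with $A\cap H_{j-1}=H_{n-1}$. We take $A_1:=H_{n-1}$. Let $v$ be the last jump of the action on $A$. If $j=n$, then $A=H_{n-2}$ acts trivially, so $w+v\le 2u\le u_n$. If $j<n$, then $H_j$ consists of $p$-th powers and acts trivially, so $w+v\le 2u_j\le u_n$.

In both cases, let $f$ be a standard polynomial of degree at most $w$ whose $\nu(w)$ coefficients lie in $sk[[s]]$ and are algebraically independent over $k$. The torsor $c_f\cdot\phi$ reduces to $\phi$ and is unramified at $t=s$. At $t=0$ it is bounded by $(u_l)$, by Lemma \ref{L5}(1) or (3). By Lemma \ref{L4} it defines a generization $\phi'$ with the same filtration. We have $\phi'_i=\phi_i$, and $\phi'_{j-1}$ is the twist of $\phi_{j-1}$ by the character of $f$.

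{\bf Step 3: twisting the cyclic part.} Let $k'$ be the base field of $\phi'$. For $l\in\llbracket j,n\rrbracket$, let $f_l$ be a standard polynomial of degree at most $u_l$. We take all the $\sum_l\nu(u_l)$ coefficients in $s'k'[[s']]$ and algebraically independent over $k'$. By Lemmas \ref{L5}(1) and \ref{L4}, the torsor $(\sum_lc_{l,f_l})\cdot\phi'$ defines a generization $\phi''$ of $\phi'$ with the same filtration, over a field $k''$. In particular, the Bertin obstruction of $\phi''$ vanishes and $N(\phi'')=N$.

It remains to prove that $\phi''$ does not lift. We assume that it does.

If $i\ge 1$, we choose $t_*$ as in Lemma \ref{L3} for $\phi_i$, with coefficients $c_a\in k''$ that are algebraically independent over the field generated by $k$ and all previous coefficients. There are at least $\dd_i-1$ of them. If $i=0$, let $t_*:=t$.

By Proposition \ref{P1}, $\phi''$ is defined with respect to $t_*$ over an algebraically closed field $k_1\supset k$ of transcendence degree at most $N-1$ over $k$. As $\phi''_i=\phi_i$, Lemma \ref{L3} shows that all $c_a$ lie in $k_1$. So $\phi''$ is defined over $k_1$ with respect to $t$ as well.

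Comparing $\phi''_{j-1}$ with $\phi_{j-1}$, we see that the coefficients of $f$ lie in $k_1$. Hence $\phi'$ is defined over $k_1$. If $f_j,\ldots,f_{l-1}$ have coefficients in $k_1$, then $\phi''_l$ differs from a homomorphism defined over $k_1$ by the character of $f_l$. So $f_l$ has coefficients in $k_1$ too. Counting all these independent elements of $k_1$, we obtain
\begin{equation}\label{EQ9}
\max(\dd_i,1)+\nu(w)+\sum_{l=j}^n\nu(u_l)\le N.
\end{equation}

{\bf Step 4: the contradiction.} By Lemma \ref{L2}(1),
\begin{equation}\label{EQ10}
N\le u_n+1+\frac{\dd_{j-1}}{p-1}.
\end{equation}
For $l\ge 1$ we have $\delta_l\le\dd_l-1+1/p$. By Lemma \ref{L2}(3), we also have $\dd_l\ge p-1$ and $\omega_l\ge u_l\ge p-1$. Since $\omega_{j-1}\le(p-2)\delta_{j-1}$, there are three cases.

{\bf Case 1: $u_j\le\omega_{j-1}$.} Here $j=n$ and $i=n-1$. Let $\dd:=\dd_{n-1}$. Inequalities (\ref{EQ9}) and (\ref{EQ10}) give
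$$\dd+\Bigl(1-\frac1p\Bigr)(u_n-1)\le u_n+1+\frac{\dd}{p-1}.$$
Moreover, $u_n/p\le\delta_{n-1}/(p-1)\le\dd/(p-1)-1/p$. Therefore
$$p-3\le\frac{p-3}{p-1}\,\dd\le 2-\frac2p,$$
which is false for $p\ge 5$.

In the other two cases Equation (\ref{EQ7}) applies, and Inequalities (\ref{EQ9}) and (\ref{EQ10}) give
\begin{equation}\label{EQ11}
\max(\dd_i,1)+\nu(w)\le\lfloor u_j/p\rfloor+1+\frac{\dd_{j-1}}{p-1}.
\end{equation}

{\bf Case 2: $\omega_{j-1}<u_j\le(p-2)\delta_{j-1}$.} Here $i=j-1$. Let $\dd:=\dd_{j-1}$. Substituting $u_j\le(p-2)(\dd-1+1/p)$ into Inequality (\ref{EQ11}), we get
$$\frac35\le\frac{p-2}{p(p-1)}\,\dd\le 1-\frac{(p-1)(p-2)}{p^2}\le\frac{13}{25},$$
which is false.

{\bf Case 3: $u_j>(p-2)\delta_{j-1}$.} Here $i=j-2$. There are three subcases.

{\bf Subcase 3.1: $w=u$ and $j=2$.} We have $M=\omega_1=u$ and $p\mid u+1$. Inequality (\ref{EQ8}) gives $\lfloor u_2/p\rfloor\le(u+1)/p$. Also $\nu(u)=\dd_1=(p-1)(u+1)/p$. So Inequality (\ref{EQ11}) implies that $p-1\le 2$, which is false.

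{\bf Subcase 3.2: $w=u$ and $j\ge 3$.} We have
$$M-\omega_{j-1}=(p-1-1/p)\,\omega_{j-2}\ge p.$$
So the maximum in Inequality (\ref{EQ8}) is $p\lfloor M/p\rfloor$, and $\lfloor u_j/p\rfloor\le u/p+\delta_{j-2}$. As $\dd_{j-1}\le u+1$, Inequality (\ref{EQ11}) gives
$$\frac45(u-1)\le\nu(u)\le\frac{u+1}{p}+\frac{u+1}{p-1}\le\frac{9}{20}(u+1).$$
Thus $u\le 25/7$, which contradicts $u\ge p-1\ge 4$.

{\bf Subcase 3.3: $w=u_j/p<u$.} Now $H_{j-2}$ is cyclic, and so $j\ge 3$. As $j-1$ is not regular, $u\le\omega_{j-2}$. Let $\dd:=\dd_{j-2}$. By Lemma \ref{L2}(1), we may replace $\dd_{j-1}$ by $\dd$ in Inequality (\ref{EQ11}). This gives
$$\dd\le\lfloor w/p\rfloor+1+\frac{\dd}{p-1}\le 1+\frac{2\dd}{p-1}\le 1+\frac{\dd}{2},$$
which contradicts $\dd\ge 4$.

Hence $\phi''$ does not lift, and Theorem \ref{T2} is proved.

\section{Proofs of Theorem \ref{T1} and Corollary \ref{C1}}\label{S7}

{\bf Proof that $(1)\Leftrightarrow(2)$.} Clearly, (1) implies (2). Suppose that a component through $X$ does not lift. By Fact \ref{F2}(2), its members that do not lift form a dense open subset. Some morphism from $\Spec k[[s]]$ to the component sends the closed point to $X$ and the generic point into this subset. So (2) fails.

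{\bf Proof that $(3)\Rightarrow(1)$.} The inertia groups of the generic member of a component through $X$ are subgroups of inertia groups of $X$. So they are cyclic, and this member lifts by the Oort Conjecture (see \cite{P}, Thm.\ 1.1). The whole component lifts by Fact \ref{F2}(2).

{\bf Proof that $(1)\Rightarrow(3)$.} Suppose that some inertia group of $X$ is a non-cyclic $p$-group, and let $\phi$ be its local action. By Fact \ref{F2}(1) and the algebraization of formal curves, each deformation of $\phi$ over $k[[s]]$ is induced by a deformation of the $G$-curve $X$. Repeating this along the chain given by Theorem \ref{T2}, we find a point of $\mathcal M_g[G]_k$ that specializes to $X$ and has a local action that does not lift. A component through this point contains $X$ and does not lift. This proves Theorem \ref{T1}.

Corollary \ref{C1}(1) follows by applying Theorem \ref{T1} to a general point of the component.

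For Corollary \ref{C1}(2), we may assume that the local action lifts, since otherwise $p$ is nilpotent in its versal deformation ring. Then $u_1\ge p-1$, so its HKG curve $X$ has genus $g\ge 2$. By Theorem \ref{T1}, some component of $\mathcal M_g[G]_{W(k)}$ through $X$ lies in characteristic $p$. So the universal deformation ring of $X$ has a minimal prime that contains $p$. By Fact \ref{F2}(1), this ring is a power series ring over the versal deformation ring of the local action. The assertion follows.

\section{Proof of Theorem \ref{T3}}\label{S8}

Let $\phi^*$ be a local action of $G$ with vanishing Bertin obstruction. We mark its invariants with a star. Let $K':=k((y))$, with $y^m=t$, be the field cut out by $\phi^*\bmod P$. All the homomorphisms constructed below lift $\phi^*\bmod P$.

Let $E$ be a simple $\mathbb F_p[C_m]$-module. Artin--Schreier theory gives
\begin{equation}\label{EQ12}
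H^1(\Pi,E)=\bigoplus_{b>0,\;p\nmid b}\bigl(E\otimes_{\mathbb F_p}ky^{-b}\bigr)^{C_m}.
\end{equation}
The summand of index $b$ is a line for $b$ in exactly $\dim E$ classes modulo $m$, and it is zero otherwise. We call these $b$ {\it admissible} for $E$. A class whose top non-zero component has index $b$ is trivial on $\Pi_{K'}^x$ for $x>b$. As $E$ is simple, it maps $\Pi_{K'}^b$ onto $E$.

Let $V$ be the Frattini quotient of $P$, and let $r\ge 2$ be its dimension. Let $P=P_0\supset\cdots\supset P_h=1$ be a chain of normal subgroups of $G$ such that each $E_i:=P_{i-1}/P_i$ is central in $P/P_i$ and is a simple $\mathbb F_p[C_m]$-module, and such that $V=P/P_d$ for some $d$. We identify $V=E_1\oplus\cdots\oplus E_d$.

{\bf Step 1: an action of $V\rtimes C_m$ that does not lift.} Suppose first that $(p,r)\neq(3,2)$. Let $B$ be a large integer. We choose integers
$$B<b_1<\cdots<b_d\le B+d\,|G|$$
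such that $b_i$ is admissible for $E_i$ and $b_i\equiv-1\pmod{|P|}$. Consider the classes in $H^1(\Pi,V)$ whose component in $H^1(\Pi,E_i)$ has top index $b_i$ for each $i$. They define local actions of $V\rtimes C_m$. They depend on
$$r\Bigl(1-\frac1p\Bigr)\frac Bm+O(1)$$
coefficients, where $O(1)$ is bounded independently of $B$. The coefficients lie in every field of definition.

Assume that the action with algebraically independent coefficients lifts. Its invariant $\dd$ is at most $b_d/m+1$. By Lemma \ref{L1} and Equation (\ref{EQ3}), its number $N$ is at most $\frac{p}{p-1}\frac Bm+O(1)$. As $r(1-1/p)>p/(p-1)$, this contradicts Proposition \ref{P1} for large $B$.

If $(p,r)=(3,2)$, then $m=1$, and we take $b_1=b_2>B$ with $b_1\equiv-1\pmod{|P|}$. The action with algebraically independent coefficients has the single jump $b_1$. It has $2\nu(b_1)=4(b_1+1)/3$ coefficients. If it lifted, this number would be $N$ by Lemma \ref{L2}(2), which again contradicts Proposition \ref{P1}.

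In both cases we spread out the HKG curve of the generic action over a $k$-variety. By Fact \ref{F2}(2), a general specialization to $k$ does not lift. We fix such a specialization with the same ramification filtration.

{\bf Step 2: extension to $G$.} For $i=d+1,\ldots,h$ in turn, we solve the embedding problem with kernel $E_i$. We then twist the solution by a class with an admissible top index $b_i\equiv-1\pmod{|P|}$ that is very large compared with all earlier choices. The result is a local action $\phi$ of $G$. It does not lift, as quotients of liftable actions lift.

For $\sigma\in P_{i-1}\setminus P_i$ we have $\iota(\langle\sigma\rangle)=\iota_i$, where
$$\iota_1=b_1+1,\qquad \iota_i=\iota_{i-1}+[P:P_{i-1}](b_i-b_{i-1}).$$
So $|P|$ divides $\iota(U)$ for $U\subset P$. For $U\not\subset P$ we have $\iota(U)=1=\iota^*(U)$. By Equation (\ref{EQ2}), $n_T=n^*_T$ for $T\not\subset P$.

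{\bf Step 3: the numbers $n_T$ with $T\subset P$ are large integers.} Let $\Sigma$ be a complement of $N_P(T)$ in $N_G(T)$. We show that both $|\Sigma|$ and $[N_P(T):T]$ divide the right hand side of Equation (\ref{EQ2}).

Let $U=\langle\tau\rangle\subset P$ contain $T$. Let $\gamma$ generate the stabilizer of $U$ in $\Sigma$, and write $\gamma\tau\gamma^{-1}=\tau^a$. Let $\vartheta(\gamma)$ be the scalar by which $\gamma$ acts on $z$ modulo $z^2$. It has the same order as $\gamma$. It is the same for $\phi$ and $\phi^*$, since $\vartheta(\gamma)^{|P|}=\gamma(y)/y$. By \cite{S1}, Ch.\ IV, Sect.\ 2, Prop.\ 9, we have
$$\vartheta(\gamma)^{\iota(U)-1}=a=\vartheta(\gamma)^{\iota^*(U)-1}\quad\textup{in }k.$$
So the order of $\gamma$ divides $\iota(U)-\iota^*(U)$. Summing over the $\Sigma$-orbits of the groups $U$, we see that the right hand sides of Equation (\ref{EQ2}) for $\phi$ and $\phi^*$ are congruent modulo $|\Sigma|$. The second one is divisible by $|\Sigma|$, hence so is the first one.

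Modulo $|P|$, the right hand side for $\phi$ is $\sum_{U\not\subset P}\mu([U:T])\,\iota^*(U)$. By M\"obius inversion, this is the number of points of $\mathcal S_{\phi^*}$ whose stabilizer in $G$ is $T$, minus the number of points whose stabilizer in $P$ is $T$. The group $N_P(T)/T$ acts freely on both sets. So $n_T$ is an integer.

If $U\subset P$ is cyclic and contains $T$ with index $p$, then $T\subset P_d$, and a generator of $T$ lies deeper in the chain than a generator of $U$. So the term $\iota(T)$ dominates in Equation (\ref{EQ2}). For $B$ large and $b_{d+1},\ldots,b_h$ increasing fast enough, we get $n_T\ge 2|G|+2$ for all $T\subset P$.

{\bf Step 4: the KGB obstruction vanishes.} We build a tuple of generators of $G$ with product $1$. If $m>1$, then by Lemma \ref{L1} the only class $T\not\subset P$ with $n_T\neq 0$ has $n_T=1$, and it is generated by an element $\sigma\tau$, where $\sigma$ generates $C_m$ and $\tau\in P$ commutes with $\sigma$. In this case we begin the tuple with $\sigma^{-1}$ and $\sigma\tau$. If $m=1$, let $\tau:=1$.

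For each class $T\subset P$ we append $n_T$ generators of conjugates of $T$. First we append a pair $(\gamma,\gamma^{-1})$ for each conjugate $\langle\gamma\rangle$ of $T$. At least two entries remain. As $p$ is odd, for every $a\ge 2$ each element of a cyclic $p$-group is a product of $a$ generators. So we can choose the remaining entries with product $\tau^{-1}$ if $T$ is the class of $\langle\tau\rangle$, and with product $1$ otherwise.

By Riemann's Existence Theorem, the tuple defines a connected $G$-cover $\mathfrak X$ of $\mathbb P^1_{\mathbb C}$. The sum of the induced Artin characters at its branch points is
$$\mathfrak a:=a_{\phi}+\reg_G-\Ind_{C_m}^G1.$$
The same is true for the HKG curve of $\phi$. For both curves, the genus $g_{\Delta}$ of the quotient by a subgroup $\Delta$ satisfies $2g_{\Delta}-2=-2[G:\Delta]+\langle\mathfrak a,\Ind_{\Delta}^G1\rangle$. So the KGB obstruction of $\phi$ vanishes, and Theorem \ref{T3} is proved.

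\section{Examples}\label{S9}

Let $p$ be odd, $q:=p^2$, and $b:=q-p-1$. The first example shows that a large tame part can make a liftable action rigid. The lift in it is of the kind constructed in \cite{M}.

\begin{ex}\normalfont\label{EX1}
Let $G:=\mathbb F_q\rtimes\mathbb F_q^{\times}$, with $p$-Sylow subgroup $P$. Let $\phi$ be the local action given by $y^{q-1}=t$ and $x^q-x=y^{-b}$. We show that $\phi$ and all its deformations in characteristic $p$ lift.

Let $\zeta_p$ be a primitive $p$-th root of unity and let $\varpi^b=(\zeta_p-1)^p$. For $a\in W(\mathbb F_q)$ with conjugate $\bar a$, let
$$F_a:=\prod_{\zeta^{q-1}=1}(1-\zeta\varpi/y)^{\Tr(a\zeta)}.$$
Up to a $p$-th power, this is a rational function. If $a$ is a unit, its Kummer cover of degree $p$ has $q-p=b+1$ branch points.

The series $\log F_a$ involves only the terms $\varpi^iy^{-i}/i$ with $i\equiv-1$ or $i\equiv-p$ modulo $q-1$. The smallest such $i$ is $b$, and $p^e\mid i$ implies that $i\ge p^eb$. So up to terms of higher valuation we have
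$$F_a=1-\frac{q-1}{b}\,\bar a\,(\zeta_p-1)^p\,y^{-b}.$$
After rescaling $y$, the Kummer covers therefore reduce to the covers of degree $p$ contained in $\phi$. Each has as many branch points as the conductor of its reduction. So the differents agree, and their compositum has good reduction by \cite{GM}, Ch.\ I, Subsect.\ 3.4. The substitutions $y\mapsto\zeta y$ permute the $F_a$. Thus $\phi$ lifts.

Consider a deformation of $\phi$ over $k[[s]]$. We can choose $y$ so that $G/P$ still acts linearly. The conductors of a non-trivial character of $P$ on the generic fiber add up to $q-p$. A branch point with $y\neq 0$ would have an orbit of $q-1$ points. The character would be ramified at $q-p$ or more of them, each with conductor at least $2$. This is impossible.

So the generic fiber is branched only at $y=0$, with jump $b$. In Equation (\ref{EQ12}) for $E=P$, the only admissible index not exceeding $b$ is $b$. Hence the geometric generic fiber is isomorphic to $\phi$, and it lifts. Thus the HKG curve of $\phi$ satisfies conditions (1) and (2) of Theorem \ref{T1} but not condition (3).
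\end{ex}

\begin{ex}\normalfont\label{EX2}
Let $G:=C_p^2$. By Example \ref{EX1}, some local action of $G$ with the single jump $b$ lifts. For this filtration $N=p^2-1$ by Lemma \ref{L2}(2). The actions with this filtration depend on $2\nu(b)=2(p-1)^2\ge N$ coefficients. By Proposition \ref{P1} and Fact \ref{F2}(2), a general one does not lift.

So for every odd $p$, liftability is not a function of the ramification filtration. In particular, no obstruction that depends only on the Artin character, such as the Hurwitz tree obstruction of \cite{BrW}, decides the lifting problem for all groups.
\end{ex}

\end{document}
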